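# Sum-free sets of density above one quarter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite abelian group whose order has no small prime factor, for example $\mathbb Z_p$ or $\mathbb F_p^n$ with $p$ large. We prove that every sum-free subset of $G$ of density $\alpha\ge\frac14+\varepsilon$ is mapped by some character into $[\alpha,1-\alpha]\subset\mathbb R/\mathbb Z$. The best previous threshold was $0.313$ for $\mathbb Z_p$, while the exact structure theorems for $\mathbb F_p^n$ required density $\frac13-O(1/p)$. The constant $\frac14$ is optimal for containment in the middle half of the circle. We also prove the covering conclusion of the $3k-4$ conjecture modulo a large prime for sets of density at least $\frac14+\varepsilon$ with $A+A+A\ne\mathbb Z_p$ or $A+A-A\neq\mathbb Z_p$.

## 1. Introduction

A subset $A$ of an abelian group is *sum-free* if $0\notin A+A-A$. Write $\mathbb Z_p=\mathbb Z/p\mathbb Z$ and $\mathbb T=\mathbb R/\mathbb Z$, and let $\|\cdot\|$ be the distance to $0$ in $\mathbb T$. A *character* is a continuous homomorphism to $\mathbb T$.

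For large $p$, the largest sum-free subsets of $\mathbb F_p^n$ have density about $\frac13$, which is attained by the preimage of $(\frac13,\frac23)$ under a character. The basic structural question is how far below $\frac13$ every sum-free set is still governed by a single character.

### Previous results

For $\mathbb F_p^n$ with $p\equiv2\pmod 3$, Versteegen [17] showed that a sum-free set of density at least $\frac13-\frac1{6p}+\frac1{p^2}$ lies in an extremal one. For $p\ge11$, Reiher and Zotova [13] found the exact threshold $\frac13-\frac2{3p}$ for this property and classified the sets of that density. They also settled the case $p=5$. These results cover a range of densities of width $O(1/p)$.

For $\mathbb Z_p$, Lev [11] proved that a sum-free set with $|A|>0.33p$ has a dilate inside $[|A|,p-|A|]$. For large $p$ the constant was lowered to $0.324$ by Deshouillers and Freiman [3], to $0.318$ by Deshouillers and Lev [4], and to $0.313$ by Candela, González-Sánchez and Grynkiewicz [1]. The last is the best bound I know of. The constant cannot be less than $0.2$, and the problem of narrowing this gap significantly is raised in [4].

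### New results

**Theorem 1.** *For every $\varepsilon>0$ there is $p_0$ with the following property. Let $G$ be a finite abelian group whose order has no prime factor below $p_0$. If $A\subset G$ is sum-free and has density $\alpha\ge\frac14+\varepsilon$, then $\chi(A)\subset[\alpha,1-\alpha]$ for some character $\chi$.*

In particular, for $p\geq p_0$ and every $n\ge1$, each sum-free $A\subset\mathbb F_p^n$ of density at least $\frac14+\varepsilon$ is mapped by a linear form into $\{K,\dots,p-K\}$, where $K=\lceil |A|/p^{n-1}\rceil$.

**Theorem 2.** *If $S$ is a measurable sum-free subset of a connected compact abelian group, of measure $\alpha>\frac14$, then $\chi(S)\subset[\alpha,1-\alpha]$ for some character $\chi$.*

**Theorem 3.** *Let $p\ge p_0(\varepsilon)$ be prime, and let $A\subset\mathbb Z_p$ satisfy $|A|\ge(\frac14+\varepsilon)p$. If $A+A+A\ne\mathbb Z_p$ or $A+A-A\ne\mathbb Z_p$, then $A$ lies in an arithmetic progression with at most $|A+A|-|A|+1\le p-2|A|+1$ terms.*

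This is the covering predicted by the $3k-4$ conjecture modulo $p$ (see [1]). Our hypothesis bounds the doubling $|A+A|/|A|$ only by $3-O(\varepsilon)$, whereas the results of [1] require doubling below $2.3$. We do not prove the general conjecture. The constant $p_0$ comes from a compactness argument and is not made explicit.

### Sharpness

Let $p$ be large and $p/5<k\le(p+1)/3$. The set $A=\{k,\dots,2k-1\}\subset\mathbb Z_p$ is sum-free. If the dilate $h\cdot A$ lies in $(p/4,3p/4)$, where $|h|<p/2$, then $|h|(k-1)<p/2$, so $|h|\le2$. For $k<p/4$, the element $k$ excludes $h=\pm1$, and the element $2k-1$ excludes $h=\pm2$. Thus $\frac14$ is the exact density threshold for containment in the middle half. For $k\geq p/4+1$, the same example shows that the interval in Theorem 1 cannot be replaced by a shorter symmetric one.

Below density $\frac14$, containment in $[\alpha,1-\alpha]$ is a weaker property, and we do not determine its threshold. In the setting of Theorem 1 that threshold is at least $\frac29$. Indeed,
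$$\{(x,y):|x-p/2|+|y-p/2|<p/3\}\subset\mathbb F_p^2$$
is sum-free of density $\frac29+o(1)$, and every nonzero linear form takes at least $2p/3-O(1)$ values on it.

### Method and tools

We do not begin with a large Fourier coefficient. As in Tao's proof of the Cauchy–Davenport theorem [16], we replace $A$ by the space of functions with spectrum in $A$. This space maps $\mathbb Z_p$ to a projective space. If $A$ lies in a short progression, the image lies on a curve of low degree.

Section 2 constructs a tangent vector to this hypothetical curve. It uses projection from points, as in Castelnuovo theory, and Koszul cycles, as in [6, 10]. We project from the quartic residues, which are permuted transitively by Galois automorphisms. Section 3 turns the tangent vector into a lift of $A$ to the integers, when $A$ is a union of boundedly many intervals and $p$ is suitable. Sections 4 and 5 remove these restrictions.

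Put $\zeta=e^{2\pi i/p}$ and $\eta_a(t)=\zeta^{at}$. For $X\subset\mathbb Z_p$, let $V_X\subset\mathbb C^{\mathbb Z_p}$ be the span of $\{\eta_a:a\in X\}$. The *support* of a space of functions is the union of the supports of its members. Besides the theorems of Cauchy–Davenport and Dirichlet, we use three published results.

**(F1) Chebotarev's theorem** (see [5, 16]). If $|T|=|X|$, then restriction $V_X\to\mathbb C^T$ is an isomorphism.

**(F2) The $3k-4$ theorem in $\mathbb Z$** (Freiman, Lev–Smeliansky, Stanchescu, Bardaji–Grynkiewicz; see [7, Theorem 7.1]). Let $X,Y\subset\mathbb Z$ be finite and nonempty, with $|X+Y|\le|X|+|Y|+\min(|X|,|Y|)-4$. Then there are progressions $P\supset X$ and $Q\subset X+Y$, with the same difference, such that $|P|\le|X+Y|-|Y|+1$ and $|Q|\ge|X|+|Y|-1$.

**(F3) Kneser's theorem for codes** (Mirandola–Zémor [12]). Let $L,U\subset\mathbb C^D$ be subspaces of full support, and let $LU$ be the span of their pointwise products. The *blocks* of $LU$ are the parts of the finest partition of $D$ for which $LU$ is the direct sum of its restrictions to the parts. If there are $b$ blocks, then $\dim LU\ge\dim L+\dim U-b$.

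Throughout, $\sigma\in\{1,-1\}$.

## 2. A tangent vector

In Sections 2 and 3, unless stated otherwise, $p=4d+1$ is prime with $d>1$, and $d^*$ is the largest proper divisor of $d$. Let $D$ be the group of nonzero fourth powers modulo $p$, and let $\Gamma=\mathbb Z_p\setminus D$. Thus $|D|=d$ and $|\Gamma|=3d+1$.

**Proposition 4.** *Suppose that $0\notin A+A+\sigma A$ and that $k=|A|=d+n$, where $n\ge\max(3,d^*)$. Let $V=V_A$ and $N=\{v\in V:v|_D=0\}$. There is a nonzero linear functional $x$ on $N$ such that, for all $v_i\in N$ and $f_i\in V$,*
$$\sum_i v_if_i=0\quad\Longrightarrow\quad\sum_i x(v_i)f_i(1)=0 .$$

The proof occupies this section. Put $W=V_{\sigma A}$. Neither $A+A+\sigma A$ nor $A+\sigma A+\sigma A$ contains $0$, so
$$\sum_{t\in\mathbb Z_p}f(t)g(t)h(t)=0\qquad(f\in V,\ g\in W,\ h\in V\cup W).\tag{1}$$
By Cauchy–Davenport, $k\le|\Gamma|$. By (F1), $\dim N=n$, and no point of $\Gamma$ is a common zero of $N$.

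### 2.1. Genericity and symmetry

We work with *generic* tuples $\mathbf v=(v_1,\dots,v_j)\in N^j$, meaning those in a suitable dense Zariski-open set. The rank of a matrix depending rationally on $\mathbf v$ is constant for generic $\mathbf v$.

For $h\in D$, choose an automorphism $\gamma$ of $\mathbb C$ with $\gamma\zeta=\zeta^h$. Let it act on functions by $(\gamma f)(ht)=\gamma(f(t))$. This is a semilinear ring automorphism fixing every $\eta_a$. It preserves $V$, $W$ and $N$, and maps dense Zariski-open subsets of $N^j$ to such subsets.

Each space of functions on $D$ constructed below depends rationally on a generic $\mathbf v$, and its construction commutes with $\gamma$. Its support and its blocks are determined by ranks, so they do not depend on the generic $\mathbf v$. They are therefore invariant under multiplication by $D$. This gives the following principle.

**(Sym)** *For generic $\mathbf v$, each such space is either zero or has support $D$. In the latter case its blocks are the cosets of a subgroup of $D$.*

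### 2.2. Cycles

Let $j\ge2$ and $r=j-1$, and let $E=\mathbb C^j$ have basis $e_1,\dots,e_j$. For $\omega\in\Lambda E$, let $[\omega]$ be the coefficient of $e_1\wedge\dots\wedge e_j$.

For $t\in\Gamma$, define $y_t\in E^*$ by $y_t(e_i)=v_i(t)$. Its kernel $M_t$ has dimension $r$. Contraction with $y_t$ is denoted by $\iota_t$, and its kernel is $\Lambda M_t$. For $X\in\{V,W\}$, define the space of *cycles*
$$Z_q(X)=\{\omega\in\Lambda^qE\otimes X:\ \omega(t)\in\Lambda^qM_t\text{ for all }t\in\Gamma\},\qquad z_q(X)=\dim Z_q(X).$$
Thus $Z_0(X)=X$ and $Z_j(X)=0$. The space $Z_1(X)$ consists of the *relations* $(f_1,\dots,f_j)\in X^j$ with $\sum v_if_i=0$.

By (F1), a cycle vanishing at $k$ points is zero. Evaluating at $k$ points of $\Gamma$, or on $D$ and at $n$ points of $\Gamma$, gives
$$z_q(X)\le k\binom rq,\qquad \dim\{\omega\in Z_q(X):\omega|_D=0\}\le n\binom rq.\tag{2}$$

**Lemma 5.** *We have*
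$$\sum_{\substack{0\le q\le r\\ q\text{ even}}}\big(z_{r-q}(V)+z_q(W)\big)\ge2^{r-1}(k+3n-1).$$
*The same holds with $V$ and $W$ interchanged.*

*Proof.* Let $\Lambda'$ and $\Lambda''$ be the parts of $\Lambda E$ of degree congruent to $r$ and to $0$ modulo $2$, respectively. Each has dimension $2^r$. For $t\in\Gamma$, consider the pairing $\beta_t(\omega,\omega')=[\iota_t\omega\wedge\omega']$ on $\Lambda'\times\Lambda''$.

Choose $u\in E$ with $y_t(u)=1$. Write $\omega=\omega_0+u\wedge\omega_1$ and $\omega'=\omega'_0+u\wedge\omega_1'$, with $\omega_i,\omega_i'\in\Lambda M_t$. Then $\beta_t(\omega,\omega')=[\omega_1\wedge u\wedge\omega_1']$. So, modulo $\Lambda M_t$, the form $\beta_t$ is a perfect pairing of spaces of dimension $2^{r-1}$.

For $\omega\in\Lambda'\otimes V$ and $\omega'\in\Lambda''\otimes W$, we have
$$\sum_{t\in\Gamma}\beta_t(\omega(t),\omega'(t))=0.$$
Indeed, the $v_i$ vanish on $D$, so this is a linear combination of sums (1) with $h=v_i$.

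Evaluate $\Lambda'\otimes V$ and $\Lambda''\otimes W$ at every $t\in\Gamma$, modulo $\Lambda M_t$. The two images are orthogonal, so their dimensions sum to at most $2^{r-1}|\Gamma|$. The kernels are the direct sums of the cycle spaces in the statement. Their total dimension is therefore at least
$$2^{r+1}k-2^{r-1}(3d+1)=2^{r-1}(k+3n-1).\qquad\square$$

### 2.3. Construction of the functionals

Take $j=2$. Lemma 5 gives $z_1(X)\ge3n-1>n$ for both choices of $X$. By (2) and (Sym), for every $P\in D$ both $Z_1(V)$ and $Z_1(W)$ contain relations that are nonzero at $P$.

If $(f_1,f_2)\in Z_1(V)$ and $(g_1,g_2)\in Z_1(W)$, then $f_1g_2-f_2g_1$ vanishes on $\Gamma$. It is orthogonal to $V$ by (1), and $V\to\mathbb C^D$ is onto. Hence it vanishes on $D$ too.

It follows that the values at $P$ of $Z_1(V)$ and of $Z_1(W)$ span the same line in $\mathbb C^2$. This line depends rationally on $(v_1,v_2)$ and is equivariant under $GL_2$, so generically it is not a coordinate axis. Thus there is a nonzero rational function $\rho_P$ on $N^2$ such that every relation for a generic pair, with coefficients in $V$ or in $W$, satisfies
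$$f_1(P)+\rho_P(v_1,v_2)f_2(P)=0.\tag{3}$$

Now take $j=3$. Lemma 5 gives $z_2(V)+z_2(W)\ge2(3n-1)$. By (2) and (Sym), one of these two cycle spaces is nonzero at every $P\in D$. Its elements can be written as triples $(f_1,f_2,f_3)$ with $v_af_b=v_bf_a$ for all $a,b$.

Choose a triple that is nonzero at $P$. By (3), $f_b(P)=\rho_P(v_a,v_b)f_a(P)$ for $a\ne b$, so all three values are nonzero. Also, $(f_2+f_3,-f_1)$ is a relation for the generic pair $(v_1,v_2+v_3)$. We obtain the identities of rational functions
$$\rho_P(v_1,v_2+v_3)=\rho_P(v_1,v_2)+\rho_P(v_1,v_3),$$
$$\rho_P(v_1,v_3)=\rho_P(v_1,v_2)\rho_P(v_2,v_3).$$

Fix a generic $s\in N$ and put $x_P=\rho_P(s,\cdot)$. An additive rational function has constant differential, so $x_P$ is a nonzero linear functional. The second identity gives $\rho_P(v,w)=x_P(w)/x_P(v)$. By (3), the following statement holds for $j=2$.

**$(T_j)$** *For generic $\mathbf v\in N^j$, every relation $(f_1,\dots,f_j)$ in $Z_1(V)$ or $Z_1(W)$ satisfies $\sum_i x_P(v_i)f_i(P)=0$ for all $P\in D$.*

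### 2.4. The induction

Let $j\ge3$ and assume $(T_{j-1})$. For $P\in D$, put $y_P(e_i)=x_P(v_i)/x_P(v_1)$, and define $M_P$ and $\iota_P$ as before. The *defect* of a relation $\kappa$ is the function $P\mapsto y_P(\kappa(P))$ on $D$. Let $L_X\subset\mathbb C^D$ be the space of defects of $Z_1(X)$. We must show that $L_V=L_W=0$.

First we note that
$$\omega(P)\in\Lambda^qM_P\qquad(\omega\in Z_q(X),\ P\in D,\ q\ne1).\tag{4}$$
This is trivial for $q=0$. For $q\ge2$, contract $\omega$ with $q-1$ coordinate functionals. The result is a relation that omits some $v_i$, so its defect vanishes by $(T_{j-1})$. Up to sign, the values of these defects at $P$ are the coordinates of $\iota_P\omega(P)$. This proves (4).

Let $\widetilde Z_1(V)$ be the space of relations in $Z_1(V)$ with zero defect, and put $\widetilde Z_q(V)=Z_q(V)$ for $q\ne1$. Let $L$ be whichever of $L_V,L_W$ has the larger dimension, and suppose that $L\ne0$. By (Sym), $L$ contains a nowhere vanishing function.

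Let $\kappa$ be a relation with defect $\lambda\in L$. Let $q$ be even, $\omega\in\widetilde Z_{r-q}(V)$ and $\omega'\in Z_q(W)$. By (1),
$$\sum_{t\in\mathbb Z_p}[\kappa(t)\wedge\omega(t)\wedge\omega'(t)]=0.$$
The terms with $t\in\Gamma$ vanish, because $\Lambda^{r+1}M_t=0$. For $P\in D$ we have $\kappa(P)\equiv\lambda(P)e_1$ modulo $M_P$. Using (4), we get
$$\sum_{P\in D}\lambda(P)\,[e_1\wedge\omega(P)\wedge\omega'(P)]=0\qquad(\lambda\in L).\tag{5}$$
For nowhere vanishing $\lambda$, the left side is a perfect pairing between $\bigoplus_P\Lambda^{r-q}M_P$ and $\bigoplus_P\Lambda^qM_P$. Together with (2), this gives
$$\dim\widetilde Z_{r-q}(V)+z_q(W)\le(d+2n)\binom rq=(k+n)\binom rq.\tag{6}$$

If $r$ is even, then $r-q\neq1$ for all even $q$. Summing (6) gives the upper bound $2^{r-1}(k+n)$ for the sum in Lemma 5, a contradiction.

Now let $r$ be odd, so that $r\ge3$. For the one exceptional term, $q=r-1$, we claim that
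$$z_1(V)+z_{r-1}(W)\le(k+n)r+n.\tag{7}$$
If $Z_{r-1}(W)$ vanishes on $D$, this follows from (2). So assume it does not.

Identify the restrictions of $\widetilde Z_1(V)$ and $Z_{r-1}(W)$ to $D$ with subspaces $Q,U\subset(\mathbb C^D)^r$, as follows. For $2\le i\le j$, the coordinate $f_i$ of $\omega$ is its coefficient of $e_i$, and the coordinate $u_i$ of $\omega'$ is $[e_1\wedge e_i\wedge\omega']$. These coordinates determine the restrictions, because $e_1\notin M_P$. Equation (5) becomes
$$\sum_{P\in D}\lambda(P)\sum_{i=2}^j f_i(P)u_i(P)=0.$$
Define subspaces of $\mathbb C^D$ by
$$Q_i=\{f_i:f\in Q,\ f_a=0\text{ for }a>i\},\qquad U_i=\{u_i:u\in U,\ u_a=0\text{ for }a<i\}.$$
Then $\dim Q=\sum\dim Q_i$ and $\dim U=\sum\dim U_i$, and $Q_i$ is orthogonal to $LU_i$. In particular, $\dim Q_i+\dim U_i\le d$ for every $i$.

Choose $i$ with $U_i\ne0$. By (Sym), $U_i$ has full support. The relations between $v_1$ and $v_i$ found in §2.3 show that $Q_i\ne0$. Hence $LU_i\ne\mathbb C^D$, and its blocks are not all singletons. By (Sym), there are at most $d^*\le n$ blocks. For this $i$, (F3) gives
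$$\dim Q_i+\dim U_i\le d-\dim L+n.$$
Summing over all indices and using (2), we obtain
$$\dim\widetilde Z_1(V)+z_{r-1}(W)\le(k+n)r-\dim L+n.$$
Since $z_1(V)-\dim\widetilde Z_1(V)=\dim L_V\le\dim L$, this proves (7).

By (6) and (7), the sum in Lemma 5 is at most $2^{r-1}(k+n)+n$. This is less than $2^{r-1}(k+3n-1)$, again a contradiction. Hence $(T_j)$ holds.

A generic $n$-tuple is a basis of $N$. So $(T_n)$ at the point $P=1$ proves Proposition 4. $\square$

## 3. Unions of intervals

The next lemma adapts the folded Wronskian argument of Guruswami and Kopparty [9], in the form used by Chen and Zhang [2] for list decoding. The reduction modulo $1-\zeta$ is as in Frenkel's proof of (F1) [5].

**Lemma 6.** *Let $|T|=d$, and let $h_1,\dots,h_\ell\in V_T$ be distinct. Let each of $S_1,\dots,S_\ell\subset\mathbb Z_p$ be a union of at most $M$ intervals. If $h_i=h_{i'}$ on $S_i\cap S_{i'}$ for all $i,i'$, then*
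$$\sum_i|S_i|\le\Big|\bigcup_iS_i\Big|+(\ell-1)d+O_{\ell,M}(1).$$

*Proof.* We use induction on $\ell$, the case $\ell=1$ being trivial. The agreement conditions are linear equations over $\mathbb Q(\zeta)$, so we may assume that the $h_i$ take values in that field.

Let $\mathcal O$ be the localization of $\mathbb Z[\zeta]$ at $(1-\zeta)$. It is a discrete valuation ring with residue field $\mathbb F_p$. Subtract $h_1$ from every function and rescale, so that all values lie in $\mathcal O$ and some value is a unit. The reductions $\bar h_i$ satisfy $\bar h_1=0$ and are not all zero.

The reduction of $V_T\cap\mathcal O^{\mathbb Z_p}$ is a translation-invariant space of dimension $d$. The operator $\Delta g(z)=g(z+1)-g(z)$ is nilpotent in characteristic $p$, so $\Delta^d$ kills this space. Hence the $\bar h_i$ are polynomials of degree less than $d$.

Choose a basis $g_1,\dots,g_s$ of their span from among the $\bar h_i$, and put $H_a=\langle g_1,\dots,g_a\rangle$. Partition the indices into
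$$J_0=\{i:\bar h_i=0\},\qquad J_a=\{i:\bar h_i\in H_a\setminus H_{a-1}\}\quad(1\le a\le s).$$
These $s+1\ge2$ parts are nonempty. Put $R_a=\bigcup_{i\in J_a}S_i$.

The polynomial
$$\Omega(z)=\det\big(g_a(z+b)\big)_{1\le a\le s,\ 0\le b<s}$$
has degree at most $sd$. To see that it is nonzero, pass to a basis with distinct degrees and replace the columns by the differences $\Delta^b$. The leading coefficient is then a nonzero multiple of the Vandermonde determinant of those degrees, which are distinct modulo $p$.

For all but $O_{\ell,M}(1)$ points $z$, the points $z,\dots,z+s-1$ lie in exactly the same sets $S_i$. Suppose that such a $z$ lies in $\nu\ge1$ of the sets $R_a$. From each corresponding part choose an index $i$ with $z\in S_i$. Subtract the polynomial chosen from the lowest part from the other chosen polynomials. This gives $\nu-1$ independent elements of $H_s$ that vanish at $z,\dots,z+s-1$. Thus $\Omega$ vanishes at $z$ to order at least $\nu-1$. Counting zeros, we find
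$$\sum_{a=0}^s|R_a|\le\Big|\bigcup_iS_i\Big|+sd+O_{\ell,M}(1).$$
By induction, $\sum_{i\in J_a}|S_i|\le|R_a|+(|J_a|-1)d+O_{\ell,M}(1)$ for every $a$. Adding these inequalities proves the lemma. $\square$

A *run* of a set in $\mathbb Z_p$ is a maximal interval contained in it.

**Proposition 7.** *For every $m$ there is $n_0(m)$ with the following property. Suppose that $A\subset\mathbb Z_p$ has at most $m$ runs, each with at least two elements. Suppose also that $A+A+\sigma A\ne\mathbb Z_p$ and $|A|-d\ge\max(n_0(m),d^*)$. Then $A$ lies in an arithmetic progression with fewer than $p/2$ terms.*

*Proof.* Translate $A$ so that $0\notin A+A+\sigma A$, and use the notation of Proposition 4.

**Step 1: a function on $A$.** By Proposition 4, there is a linear functional $\Xi$ on $\mathbb C^{\mathbb Z_p}$ with $\Xi(vf)=x(v)f(1)$ for all $v\in N$ and $f\in V$. Extend $x$ linearly to $V$, and put
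$$\xi(z)=\zeta^{-z}\Xi(\eta_z),\qquad F(a)=\zeta^{-a}x(\eta_a),\qquad\mathcal W=V_{D-1}.$$
The space $\mathcal W$ is translation-invariant and contains the constants, and $\mathcal W=\Delta\mathcal W+\mathbb C$.

For $c\in A$, the functional $v\mapsto\Xi(v\eta_c)-\zeta^cx(v)$ on $V$ vanishes on $N$. It is therefore a combination of evaluations at points of $D$. Applying it to $\eta_a$, we find $w_c\in\mathcal W$ such that
$$\xi(a+c)=F(a)+w_c(a+c)\qquad(a,c\in A).\tag{8}$$
Since $x|_N\ne0$, the function $F$ is not the restriction of an element of $\mathcal W$.

Let $A^\circ=\{a\in A:a+1\in A\}$, so that $|A^\circ|\ge k-m\ge d$. Comparing (8) at $(a+1,c)$ and at $(a,c+1)$ gives
$$\Delta F(a)=(w_{c+1}-w_c)(a+c+1)\qquad(a,c\in A^\circ).\tag{9}$$
Hence $\Delta F=\Delta w+\lambda$ on $A^\circ$ for some $w\in\mathcal W$ and $\lambda\in\mathbb C$.

Replace $F$ by $F-w$ and $w_c$ by $w_c+w(\cdot-c)$. Then (8) and (9) still hold, $F$ is nonconstant, and $\Delta F=\lambda$ on $A^\circ$. By (9) and (F1), $w_{c+1}-w_c=\lambda$ identically for $c\in A^\circ$. So $g_c=w_c-F(c)\in\mathcal W$ depends only on the run containing $c$, and
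$$\xi(a+c)=F(a)+F(c)+g_c(a+c)\qquad(a,c\in A).\tag{10}$$

**Step 2: a class with a small sumset.** Partition $A$ into classes $C_1,\dots,C_\ell$ according to the function $\Delta g_c$. Each class is a union of runs, so $\ell\le m$.

If $c,c'$ lie in the same class, then $g_c-g_{c'}$ is constant. It vanishes at $c+c'$ by (10), so it is zero. Therefore, for every $i$,
$$F(a)+F(c)\ \text{ depends only on }a+c,\ \text{ for }(a,c)\in A\times C_i.\tag{11}$$

By (10), the function $\Delta g_c$ belonging to $C_i$ equals $\Delta\xi-\lambda$ on $A^\circ+C_i$. Thus Lemma 6 applies to these functions and sets. No run is a singleton, so $|A+C_i|\le|A^\circ+C_i|+m^2$. Also $|A+A|\le p-k$. Hence
$$\sum_i|A+C_i|\le p-k+(\ell-1)k+O_m(1).$$

Put $\delta_i=|A+C_i|-k-|C_i|$. Cauchy–Davenport gives $\delta_i\ge-1$, and the last display gives
$$\sum_i\delta_i\le p-3k+O_m(1)=k-4n+O_m(1).$$
Thus every $\delta_i$ is at most $k-4n+O_m(1)$. Since $\sum|C_i|=k$, some $i$ also satisfies $\delta_i\le|C_i|-4n/m+O_m(1)$. If $n_0$ is large enough, this class $C=C_i$ satisfies
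$$|A+C|\le k+2|C|-2m-4,\qquad |A+C|-|C|+1<p/2.\tag{12}$$

**Step 3: $\lambda\ne0$.** Suppose that $\lambda=0$. Then $F$ takes at most $m$ values. Passing to its real or imaginary part, we may assume that $F$ is real and nonconstant and satisfies (11). List its level sets on $A$ as $A_1,\dots,A_u$ and those on $C$ as $B_1,\dots,B_v$, in increasing order of value. Here $u\ge2$.

We use the lattice-path estimate familiar from planar sumsets [8]. Along a monotone lattice path from $(1,1)$ to $(u,v)$, the sets $A_i+B_j$ are disjoint by (11). Each has at least $|A_i|+|B_j|-1$ elements. A uniformly random path has on average $1+(v-1)/u$ points in each row and $1+(u-1)/v$ points in each column. Therefore
$$|A+C|\ge k+|C|+\frac{v-1}{u}k+\frac{u-1}{v}|C|-2m\ge k+2|C|-2m.$$
Here we used $k\ge|C|$, and $\frac{v-1}u+\frac{u-1}v\ge1$ for $u\ge2$. This contradicts (12).

**Step 4: lifting to $\mathbb Z$.** Lift each run to an interval of integers in $[0,2p)$, and write $\tilde a$ for the lift of $a$. Then $F(a)=\lambda\tilde a+o(a)$, where $o$ is constant on runs.

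Suppose that $a+c=a'+c'$ with $a,a'\in A$ and $c,c'\in C$. Then $\tilde a+\tilde c-\tilde a'-\tilde c'=\nu p$ for an integer $\nu$ with $|\nu|\le3$. With $\theta=\lambda p$, statement (11) says that
$$\theta\nu+o(a)+o(c)-o(a')-o(c')=0.$$
Regard all these equations as a homogeneous system in $\theta$ and the at most $m$ values of $o$. Its coefficients are bounded integers, and it has a solution with $\theta\ne0$. So it has an integer solution $(\theta',o')$ with $0<|\theta'|=O_m(1)$. For large $n_0$ we have $p\nmid\theta'$.

Put $\phi(a)=\theta'\tilde a+p\,o'(a)\in\mathbb Z$. Then $\phi(a)\equiv\theta'a\pmod p$, so $\phi$ is injective. Moreover $\phi(a)+\phi(c)$ depends only on $a+c$ for $(a,c)\in A\times C$, so $|\phi(A)+\phi(C)|\le|A+C|$. By (12) and (F2), $\phi(A)$ lies in a progression with fewer than $p/2$ terms. Reducing modulo $p$ and dividing by $\theta'$ proves the proposition. $\square$

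We also need a standard consequence of (F2), valid for every prime $p$.

**Lemma 8.** *Let $A\subset\mathbb Z_p$ lie in an interval with fewer than $p/2$ terms. Suppose that $k=|A|\ge p/4+1$ and $A+A+\sigma A\ne\mathbb Z_p$. Then $A$ lies in an interval with at most $|A+A|-k+1$ terms, and $A+\sigma A$ contains an interval with $2k-1$ terms. If $\sigma=-1$, the latter can be taken to be $[-k+1,k-1]$.*

*Proof.* Both $A+A$ and $A+\sigma A$ have at most $p-k\le3k-4$ elements. Their sizes do not change when the interval containing $A$ is lifted to $\mathbb Z$. Apply (F2) to each. The common difference is $1$, since $2(k-1)\ge p/2$.

If $\sigma=-1$, the resulting interval in $A-A$ has more than $p/2$ terms and lies in $(-p/2,p/2)$, so it contains $0$. Its union with its negative contains $[-k+1,k-1]$. $\square$

## 4. Connected compact groups

**Proposition 9.** *Let $K$ be a connected compact abelian group with Haar probability measure $\mu$. Let $S\subset K$ have measure $\alpha>\frac14$, and suppose that $(1_S*1_S*1_{\sigma S})(z_0)=0$ for some $z_0$.*

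*(a) Some nonzero character maps almost all of $S$ into a closed arc of length less than $\frac12$.*

*(b) If $\sigma=-1$, then every such character $\chi$ satisfies $\mu(S\cap(S+x))>0$ whenever $\|\chi(x)\|<\alpha$.*

*Proof.* Fix $\alpha'\in(\frac14,\alpha)$. Let $Z$ be the zero set of the continuous function $1_S*1_{\sigma S}$. By hypothesis, $z_0-y\in Z$ for almost every $y\in S$.

**Reduction to a torus.** Choose symmetric neighbourhoods $U_\nu$ of $0$ such that $1_S*1_{U_\nu}/\mu(U_\nu)\to1_S$ almost everywhere. If this limit equals $1$ at both $a$ and $b$, then $a+\sigma b\notin Z$. Indeed, for large $\nu$ each of the conditions $a+u\in S$ and $b-\sigma u\in S$ holds for more than half of all $u\in U_\nu$.

By inner regularity there is therefore a compact $S_0\subset S$ with $\mu(S_0)>\alpha'$, with $z_0-S_0\subset Z$, and with $S_0+\sigma S_0$ disjoint from $Z$. By compactness, some neighbourhood $O$ of $S_0$ satisfies
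$$z_0\notin O+O+\sigma O,\qquad Z\cap(O+\sigma O)=\varnothing.$$

Characters generate the topology of $K$, and $K$ is connected. So there are a continuous surjective homomorphism $\varpi:K\to\mathbb T^s$ and a finite union $B$ of closed boxes with $S_0\subset\varpi^{-1}(B)\subset O$. Let $\beta>\alpha'$ be the measure of $B$. When proving (b), we also arrange that the given $\chi$ factors through $\varpi$ and maps $B$ into a closed arc of length less than $\frac12$.

**Discretization.** Let $L\to\infty$ through the integers. The preimage of $B$ under $u\mapsto(u,Lu,\dots,L^{s-1}u)$ is a union of finitely many arcs of $\mathbb T$, say $m_L$.

By Dirichlet's theorem, choose a prime $p=p_L$ that is congruent to $5$ modulo $8$ and to $2$ modulo every odd prime up to $L$. Choose it so large that $p/(n_0(m_L)+m_L+L^s)\to\infty$. Then $d=(p-1)/4$ satisfies $d^*<d/L$.

The homomorphisms
$$\pi_L:\mathbb Z_p\to\mathbb T^s,\qquad\pi_L(t)=(t,Lt,\dots,L^{s-1}t)/p,$$
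equidistribute, by Weyl's criterion. Let $A_L$ be $\pi_L^{-1}(B)$ with its singleton runs deleted. Then $|A_L|/p\to\beta$. The set $B+B+\sigma B$ is closed and proper, so $A_L+A_L+\sigma A_L\ne\mathbb Z_p$ for large $L$.

By Proposition 7, some nonzero character $\psi_L$ of $\mathbb Z_p$ maps $A_L$ into fewer than $p/2$ consecutive multiples of $1/p$. For (b), we may simply take $\psi_L=\chi\circ\pi_L$.

For (a), we show that $\psi_L$ has this form along a subsequence. After a rotation, $\psi_L(A_L)$ lies in $[-\frac14,\frac14]$. At most $p/5+2$ of its points lie outside $[-\frac3{20},\frac3{20}]$. Hence, for large $L$,
$$\Big|\frac1p\sum_{a\in A_L}e^{2\pi i\psi_L(a)}\Big|>\frac1{50}.$$
Choose a trigonometric polynomial $g$ with $\|g-1_B\|_1<\frac1{100}$. By equidistribution, $g\circ\pi_L$ has a nonzero Fourier coefficient at $\psi_L$ for large $L$. Since $g$ has finitely many frequencies, $\psi_L=\chi\circ\pi_L$ along a subsequence, for a fixed nonzero character $\chi$ of $\mathbb T^s$. We regard $\chi$ also as a character of $K$.

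**Passage to the limit.** Apply Lemma 8 to the appropriate dilate of $A_L$. It gives $A_L+\sigma A_L\supset\psi_L^{-1}(J_L)$ for an arc $J_L$ of length $2\beta+o(1)$, which is centred at $0$ if $\sigma=-1$.

Pass to a subsequence on which these arcs converge, and let $J$ be the interior of the limit. The images of the $\pi_L$ become dense and $B+\sigma B$ is closed. Hence $B+\sigma B\supset\chi^{-1}(J)$ in $\mathbb T^s$, and so
$$\chi(Z)\cap J=\varnothing.$$
The arc $J$ has length $2\beta>\frac12$, and $z_0-y\in Z$ for almost every $y\in S$. This proves (a). If $\sigma=-1$, then $J\supset(-\alpha',\alpha')$. Letting $\alpha'\to\alpha$ proves (b). $\square$

**Proof of Theorem 2.** Apply Proposition 9 with $\sigma=-1$ and $z_0=0$. Every $x\in S$ satisfies $S\cap(S+x)=\varnothing$, so $\|\chi(x)\|\ge\alpha$. $\square$

## 5. Finite groups

### 5.1. The limit object

We use a standard ultraproduct construction (compare [14, 15]). Let $A_\nu\subset G_\nu$, where the least prime factor of $|G_\nu|$ tends to infinity. Take limits along a nonprincipal ultrafilter. Let $\mathbf A\subset\mathbf G$ be the ultraproducts, with Loeb measure.

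A sequence of characters $\chi_\nu$ defines a *limit character* $(x_\nu)\mapsto\lim\chi_\nu(x_\nu)$. A nonzero character of a finite group takes some value of norm at least $\frac13$. So a limit character is zero only if almost all the $\chi_\nu$ are zero. Consequently the limit characters form a torsion-free group, and their exponentials are orthonormal.

By Bessel's inequality, only countably many limit characters correlate with $1_{\mathbf A}$. Let $K$ be the dual of the discrete group they generate. Then $K$ is compact, metrizable and connected, and the natural homomorphism $\pi:\mathbf G\to K$ preserves measure. Define $F:K\to[0,1]$ by $F\circ\pi=\mathbb E(1_{\mathbf A}\mid\pi)$, and put $S=\{F>0\}$. We need three properties.

1. We have $\int F=\lim|A_\nu|/|G_\nu|$, and almost all of $\mathbf A$ lies in $\pi^{-1}(S)$.
2. If $A_\nu\cap(A_\nu+x_\nu)=\varnothing$ and $x=\pi((x_\nu))$, then $F(y)+F(y+x)\le1$ almost everywhere.
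3. If $z_\nu\notin A_\nu+A_\nu+\sigma A_\nu$ and $z=\pi((z_\nu))$, then $(1_S*1_S*1_{\sigma S})(z)=0$.

The first two follow by taking conditional expectations. For the third, start from
$$\sum_\chi\widehat{1_{A_\nu}}(\chi)^2\,\widehat{1_{A_\nu}}(\sigma\chi)\,e^{2\pi i\chi(z_\nu)}=0.$$
By Parseval's identity, the terms with $|\widehat{1_{A_\nu}}(\chi)|\le\tau$ contribute at most $\tau$ in absolute value, and there are at most $\tau^{-2}$ other terms. Take the limit in $\nu$ and then let $\tau\to0$. This gives $(F*F*F(\sigma\,\cdot))(z)=0$, which implies property 3.

### 5.2. Proof of Theorem 1

It suffices to find a character with $\|\chi(a)\|>\frac14$ for every $a\in A$. Indeed, let $t>\frac14$ be the least of these norms. Changing the sign of $\chi$ if necessary, choose $x\in A$ with $\chi(x)=t$. Send $a\in A$ to $a$ if $\chi(a)\in[t,2t)$, and to $a-x$ otherwise. This map is injective because $A$ is sum-free. Its image lies in $\chi^{-1}([t,2t))$, because $1-2t<2t$. That set has density exactly $t$, since $t\in\chi(G)$. Hence $\alpha\le t$, as required.

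Suppose that the theorem fails for some $\varepsilon$, and apply §5.1 to a sequence of counterexamples. Then $\mu(S)\ge\int F>\frac14$. By property 3, Proposition 9 applies with $\sigma=-1$ and $z_0=0$. After changing $F$ on a null set, we obtain a nonzero character $\chi=\lim\chi_\nu$ that maps $S$ into an arc of length less than $\frac12$. Let $\tilde\chi:S\to\mathbb R$ be the corresponding lift to an interval.

Each $A_\nu$ is a counterexample, so it contains some $x_\nu$ with $\|\chi_\nu(x_\nu)\|\le\frac14$. By property 2, there is $x\in K$ with $\|\chi(x)\|\le\frac14$ and $F(y)+F(y+x)\le1$ almost everywhere.

The map $\chi$ is open, and translation is continuous in $L^1$. So we can choose $x'$ near $x$, with $0<\|\chi(x')\|\le\frac14$, such that
$$F'(y)=\min\big(F(y),\,1-F(y+x')\big)$$
has integral greater than $\frac14$. Clearly $F'(y)+F'(y+x')\le1$.

Represent $\chi(x')$ by a real number $t$ with $0<|t|\le\frac14$. If $y$ and $y+x'$ both lie in $S$, then $\tilde\chi(y+x')-\tilde\chi(y)=t$. Hence $\lfloor\tilde\chi/t\rfloor$ has opposite parities at these two points. For $0<\theta<1$, put
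$$S_\theta=\{y\in S:\lfloor\tilde\chi(y)/t\rfloor\text{ even},\ F'(y)>\theta\}\ \cup\ \{y\in S:\lfloor\tilde\chi(y)/t\rfloor\text{ odd},\ F'(y)>1-\theta\}.$$
Then $S_\theta\cap(S_\theta+x')=\varnothing$. Moreover,
$$\int_0^1\mu(S_\theta)\,d\theta=\int F'>\tfrac14.$$
So some $\theta$ satisfies $\mu(S_\theta)>\frac14\ge\|\chi(x')\|$. This contradicts Proposition 9(b), applied to $S_\theta$ and the same character $\chi$. $\square$

### 5.3. Proof of Theorem 3

Suppose that there are counterexamples $A_\nu\subset\mathbb Z_{p_\nu}$ with $p_\nu\to\infty$. We may assume that $z_\nu\notin A_\nu+A_\nu+\sigma A_\nu$ for a fixed $\sigma$.

Apply §5.1 and Proposition 9(a), and enlarge the resulting arc slightly. Along the ultrafilter, nonzero characters $\chi_\nu$ then map all but $o(p_\nu)$ elements of $A_\nu$ into a fixed arc of length less than $\frac12$. So for some $\nu$, after a dilation, a subset $A'\subset A_\nu$ with $|A'|\ge p_\nu/4+1$ lies in an interval with fewer than $p_\nu/2$ terms.

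By Lemma 8, $A'+\sigma A'$ contains an interval with more than $p_\nu/2$ terms. The set $z_\nu-A_\nu$ avoids this interval. Hence all of $A_\nu$ lies in an interval with fewer than $p_\nu/2$ terms.

Lemma 8, now applied to $A_\nu$, covers it by an interval with at most $|A_\nu+A_\nu|-|A_\nu|+1$ terms. Since $|A_\nu+A_\nu|\le p_\nu-|A_\nu|$, the set $A_\nu$ is not a counterexample. $\square$
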